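\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem*{motto*}{Motto}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\DD}{\mathbf D}
\newcommand{\DDh}{\widehat{\mathbf D}}
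\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\wh}{\widehat}
\newcommand{\an}{\mathrm{an}}
\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\LogPic}{LogPic}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator*{\colim}{colim}

\title{Fourier--Mukai duality for the logarithmic Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Mukai's duality to the logarithmic Jacobian of a family of stable curves, and in particular to the universal one over $\Mb_{g,n}$. Its logarithmic derived category is the union of the derived categories of all of its polyhedral models. We prove that every relatively nef extension of the theta bundle defines a Fourier--Mukai autoequivalence of this category whose kernel is a line bundle. After a completion along the boundary there is a canonical transform, which satisfies Fourier inversion and exchanges convolution with the tensor product. Both results rest on a vanishing theorem that we deduce from the convexity of tropical theta functions.
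\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Jacobian of a family of smooth curves is a principally polarized abelian scheme. By a theorem of Mukai \cite{Muk}, its Poincar\'e bundle defines an autoequivalence of its derived category, and this autoequivalence turns convolution into the tensor product.

When the curves degenerate, the Jacobian can be replaced by a \emph{fine compactified Jacobian}. Arinkin \cite{Ari} and Melo--Rapagnetta--Viviani \cite{MRV2} extended the Poincar\'e bundle to a Cohen--Macaulay sheaf on such spaces and proved that it still defines a derived equivalence. But a compactified Jacobian depends on a stability condition, and it is not a group. In particular the addition map does not extend to it, and the relation between the transform and the group law is no longer visible.

Logarithmic geometry restores the group law. The \emph{logarithmic Jacobian} $\LogPic^0$ of Molcho--Wise \cite{MW} is canonical, proper, logarithmically smooth and a group. It is not algebraic, but it has many algebraic \emph{models}, which come from subdividing the tropical Jacobian and extracting roots. Fine compactified Jacobians are among them: their subdivisions are those of the universal tropical Jacobian studied in \cite{AP, MMUV}. The Poincar\'e object of $\LogPic^0$, however, is a torsor under $\mathbb G_{m,\log}$, and not a line bundle. It is represented by many different line bundles on many different models, and the choice matters \cite[\S1.5]{BMP}. It is therefore not evident that the logarithmic Jacobian has a Fourier--Mukai transform at all.

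The goal of this article is to construct one.

\begin{motto*}
The logarithmic Jacobian satisfies Mukai's duality, provided that one works on all of its models at once. The role of flatness of the Poincar\'e bundle is played by convexity of the theta function.
\end{motto*}

We work over an algebraically closed field $k$ of characteristic zero. Let $S$ be a smooth, connected, separated Deligne--Mumford stack of finite type with a normal crossing divisor $\partial$. We fix a morphism $S\to\Mb_{g,n}$, with $g,n\geq1$, that sends $S^\circ=S\setminus\partial$ to the locus of smooth curves. The main example is $S=\Mb_{g,n}$. We write $\pi\colon A\to S$ for the logarithmic Jacobian, $e$ for its zero section, $\mu\colon A\times_SA\to A$ for its addition and $\omega$ for the determinant of the Hodge bundle. Over $S^\circ$ it is the usual Jacobian $A^\circ$.

The Motto has two precise forms, one coherent and one adelic.

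\subsection{The coherent perspective}
The \emph{logarithmic derived category} of $A$ is
\[
\DD(A)=\colim_{X\to A}\Perf(X),
\]
where $X$ runs over all models of $A$ (Definition \ref{D:cat}). The transition functors are fully faithful. Thus $\DD(A)$ contains the category of perfect complexes of every fine compactified Jacobian, and it involves no choices. It has a tensor product and also a \emph{convolution} $F*F'=\mu_*(p_1^*F\otimes p_2^*F')$, with unit $e_*\cO$.

A \emph{theta model} is a relatively nef line bundle $L$, on some model of $A$, that induces the canonical principal polarization of $A^\circ$. The determinant of cohomology provides one (Proposition \ref{P:theta}). A theta model gives an extension of the Poincar\'e bundle,
\begin{equation}\label{E:PL}
P_L=\mu^*L\otimes p_1^*L^{-1}\otimes p_2^*L^{-1}\otimes e^*L ,
\end{equation}
which is a line bundle on a model of $A\times_SA$.

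\begin{maintheorem}\label{T:A}
Let $L$ be any theta model.
\begin{enumerate}
\item The object $L$ is invertible for convolution:
\[
L*[-1]^*L^{-1}\cong e_*\omega^{-1}[-g].
\]
\item The functor
\[
\Phi_L\colon\DD(A)\longrightarrow\DD(A),\qquad F\longmapsto p_{2*}(p_1^*F\otimes P_L)
\]
is an equivalence. A quasi-inverse has kernel $P_L^{-1}\otimes\omega[g]$. Over $S^\circ$, the functor $\Phi_L$ is Mukai's transform.
\end{enumerate}
\end{maintheorem}

\subsection{The adelic perspective}
The functor $\Phi_L$ depends on $L$, and its kernel is not bilinear. In fact no extension of the Poincar\'e bundle to a model is bilinear once the family has a non-separating node (Remark \ref{R:nogo}). Both defects disappear after a completion along the boundary. We define a category $\DDh(A)$ by adjoining filtered colimits and ignoring objects that are killed by all roots of an equation of $\partial$ (Definition \ref{D:hat}). It contains $\DD(A)$ as a full subcategory. In $\DDh(A\times_SA)$, Tate's limit of the extensions $P_L$ exists. We call it the \emph{canonical Poincar\'e bundle} $\wh P$.

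\begin{maintheorem}\label{T:B}
The object $\wh P$ is independent of $L$. Let $\wh\Phi\colon\DDh(A)\to\DDh(A)$ be the functor with kernel $\wh P$.
\begin{enumerate}
\item The functor $\wh\Phi$ is an equivalence, and
\[
\wh\Phi\circ\wh\Phi\cong[-1]^*(-)\otimes\omega^{-1}[-g].
\]
\item There are natural isomorphisms
\[
\wh\Phi(F*F')\cong\wh\Phi(F)\otimes\wh\Phi(F'),\qquad
\wh\Phi(F\otimes F')\cong\big(\wh\Phi(F)*\wh\Phi(F')\big)\otimes\omega[g].
\]
\item Suppose that some theta model is symmetric on $A^\circ$. Let $\wh L$ be its canonical limit and let $\Theta=\wh L\otimes(-)$. Then $\pi_*\wh L$ is invertible and
\[
(\Theta\circ\wh\Phi)^3\cong(-)\otimes\pi_*\wh L\otimes\omega^{-1}[-g].
\]
Hence $\mathrm{SL}_2(\ZZ)$ acts on $\DDh(A)$, up to shifts and twists from the base.
\end{enumerate}
\end{maintheorem}

\subsection{Cohomology of the Poincar\'e bundle}
Both theorems follow from one computation. For $\ell\geq1$ let $P_\ell$ be the extension of the Poincar\'e bundle with $P_\ell^{\otimes\ell^2}\cong([\ell]\times[\ell])^*P_L$ (Definition \ref{D:Pl}). Thus $P_1=P_L$.

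\begin{maintheorem}\label{T:C}
For every theta model and every $\ell\geq1$ we have $p_{2*}P_\ell\cong e_*\omega^{-1}[-g]$ in $\DD(A)$.
\end{maintheorem}

The main point is that a certain line bundle on a degenerate abelian variety has no cohomology. This line bundle is in general not numerically trivial, and it has degrees of both signs on the components. We decompose its cohomology into weights for the torus. Each weight is governed by the superlevel sets of a function $f(x+v)-f(x)$, where $f$ is a tropical theta function. Convexity of $f$ makes this function monotone in the direction $v$, and so its superlevel sets have no compactly supported cohomology.

\subsection{Earlier work}
The equivalences of \cite{Ari, MRV2} concern fixed compactified Jacobians; see \cite{BFIM} for a version on the partial compactification of the universal abelian variety. The closest earlier work is that of Bae--Molcho--Pixton \cite{BMP}, who obtain Arinkin's kernel from a line bundle on a logarithmic modification. Foundations for logarithmic coherent sheaves are developed in \cite{DHKMS}, and a calculus of logarithmic kernels in \cite{GHH}. To our knowledge, no Fourier--Mukai equivalence was known on a category containing all models, and none compatible with convolution over the boundary.

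Several ingredients are borrowed. The formal manipulations of kernels are Mukai's. The depth argument in Section \ref{S:coh} goes back to Mumford \cite[\S13]{Mum} and is also used in \cite{Ari}. The weight decomposition on Mumford models is in the spirit of \cite{AN}. That convex objects are invertible for convolution is familiar from the coherent-constructible correspondence \cite{FLTZ}. The category $\DDh$ is a variant of Vaintrob's category \cite{Vai}, and $\wh P$ is modelled on the invariant adelic line bundles of Yuan--Zhang \cite{YZ}.

We do not claim that $\Phi_L$ preserves the derived category of any single model, nor that it restricts to the functor of \cite{Ari, MRV2}. We use neither of those results.

\section{Logarithmic derived categories}\label{S:cat}

This section defines the categories we work with and constructs the direct images needed for integral transforms.

\subsection{Models}
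All logarithmic structures and their fiber products are fine and saturated. A \emph{toroidal stack} is a separated Deligne--Mumford stack $X$ of finite type with a logarithmic structure that is logarithmically smooth over $k$. It is normal and Cohen--Macaulay. Its \emph{interior} $X^\circ$ is the dense open substack where the logarithmic structure is trivial.

A \emph{logarithmic alteration} is a morphism that, \'etale locally on the target, is pulled back from the morphism of toric stacks given by a subdivision of a cone together with compatible sublattices of finite index. Logarithmic modifications and root stacks are examples. We use the following standard facts; see \cite{AK, Mol}.
\begin{enumerate}[label=(L\arabic*)]
\item Logarithmic alterations are proper, logarithmically \'etale monomorphisms, stable under composition and base change. If $X$ is toroidal, a logarithmic alteration $\rho\colon X'\to X$ is an isomorphism over $X^\circ$ and satisfies $R\rho_*\cO_{X'}=\cO_X$. There is such an $X'$ that is smooth with normal crossing boundary.
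\item If $Z\to T$ is a proper, surjective, logarithmically smooth morphism of toroidal stacks, there is a logarithmic alteration $T'\to T$ such that $Z\times_TT'\to T'$ is saturated.
\end{enumerate}
A proper, logarithmically smooth, saturated morphism is called \emph{weakly semistable}. It is flat with reduced fibers, and its logarithmic base changes agree with those of the underlying stacks.

\begin{definition}\label{D:cat}
A \textbf{logarithmic space} is a stack $\cX$ on logarithmic schemes that admits a logarithmic alteration $X\to\cX$ from a toroidal stack. Any such $X$ is a \textbf{model} of $\cX$. We set
\[
\DD(\cX)=\colim_X\Perf(X),
\]
the colimit of stable $\infty$-categories over all models, along derived pullback.
\end{definition}

By (L1) the models form a cofiltered system, the transition functors are fully faithful, and all models have the same interior $\cX^\circ$. A morphism $u\colon\cX\to\cX'$ pulls every model of $\cX'$ back to a logarithmic alteration of $\cX$. It therefore induces a tensor functor $u^*\colon\DD(\cX')\to\DD(\cX)$. All functors are derived, and we suppress pullbacks from $S$ in the notation.

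A \emph{boundary divisor} on $\cX$ is a Cartier divisor on some model, supported outside the interior, up to pullback to finer models. Since root stacks are allowed, boundary divisors form an ordered $\QQ$-vector space. An \emph{extension} of a line bundle on $\cX^\circ$ is a line bundle on some model together with an isomorphism over $\cX^\circ$. Two extensions $\cN,\cN'$ differ by a unique boundary divisor, which we write as $\cN-\cN'$.

\subsection{The logarithmic Jacobian}
Let $A=\LogPic^0$ be the logarithmic Jacobian of the family of curves over $S$, a commutative group object \cite{MW}. Since $n\geq1$, there is a general universal stability condition $\phi$ of degree zero arbitrarily close to $0$ \cite{KP}. Let $J\to S$ be the corresponding fine compactified Jacobian, and let $G\to S$ be the semiabelian scheme of line bundles of multidegree zero. We collect the known facts that we need.

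\begin{proposition}\label{P:J}
\leavevmode
\begin{enumerate}[label=(J\arabic*)]
\item The stack $J$ is a model of $A$, with interior $A^\circ$. The morphism $J\to S$ is representable and weakly semistable. Its geometric fibers are connected of dimension $g$, with trivial dualizing sheaf.
\item The scheme $G$ is open in $J$ and contains the zero section. The morphism $G\to S$ is strict and smooth, with geometrically connected fibers.
\item Let $R=k[[t]]$, and let $\Spec R\to S$ send the generic point to $S^\circ$. Then the formal completion of $J_R$ is a Mumford model of its generic fiber.
\end{enumerate}
\end{proposition}

\begin{proof}
That $J\to A$ is a logarithmic modification is explained in \cite[\S4]{HMPPS}; see also \cite{BMP}. By \cite[\S3]{MMUV}, the map $J\to S$ is locally the composition of a smooth map with the base change of a product of maps $t_i=x_iy_i$. Hence it is weakly semistable. The statement on the fibers is in \cite{MRV1}. Part (J2) holds because line bundles of multidegree zero are $\phi$-stable for small $\phi$. Part (J3) is \cite[Theorem~1.1]{CPS}.
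\end{proof}

By (J1), the relative dualizing sheaf of $J$ is pulled back from $S$. Restricting it to the zero section identifies it with $\omega$. By duality,
\begin{equation}\label{E:top}
R^g\pi_*\cO_J\cong\omega^{-1},
\end{equation}
compatibly with base change. Note also that on a model of a fiber power of $A$ the support of $\partial$ is the entire boundary. Hence every boundary divisor $W$ on such a space is \emph{bounded}: we have $-c\,\partial\leq W\leq c\,\partial$ for some $c$. We write this as $|W|\leq c\,\partial$.

\begin{remark}
Apart from the existence of a theta model, the rest of the article uses only (J1)--(J3). Our theorems therefore hold for any logarithmic abelian variety with these three properties and a relatively nef extension of a principal polarization.
\end{remark}

\subsection{Direct images}

\begin{lemma}\label{L:G}
Let $T$ be a toroidal stack over $S$. Every logarithmic alteration of $G_T$ has the form $G_{T'}$ for a logarithmic alteration $T'\to T$.
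\end{lemma}

\begin{proof}
A logarithmic alteration of $G_T$ is a family of subdivisions with sublattices, one for the cone of each geometric point, compatible with specialization. By (J2) the characteristic monoid of $G_T$ is pulled back from $T$, and the fibers of $G_T\to T$ are connected. So the family is constant along these fibers. The alteration is thus the pullback of its restriction $T'$ to the zero section.
\end{proof}

\begin{proposition}\label{P:push}
Let $T$ be a logarithmic space over $S$. Let $\pi\colon A_T\to T$ be the projection and $e\colon T\to A_T$ the zero section. The functors $\pi^*$ and $e^*$ have right adjoints $\pi_*$ and $e_*$. These satisfy the projection formula and commute with base change along every morphism $u\colon T_1\to T$ of logarithmic spaces.
\end{proposition}

\begin{proof}
Let $F\in\DD(A_T)$. By (L2), it is represented on a model $Z$ that is weakly semistable over a model $T'$ of $T$. This morphism is proper and flat, and we are in characteristic zero. Hence the direct image $R\pi_*F$ on $T'$ is perfect, satisfies the projection formula and commutes with base change.

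Let $T_1'$ be a model of $T_1$ that maps to $T'$. Then $Z\times_{T'}T_1'$ is a model of $A_{T_1}$, weakly semistable over $T_1'$, and its underlying stack is the ordinary fiber product. For $u=\mathrm{id}$ this shows that
\[
\Hom(\pi^*F',F)=\Hom(F',R\pi_*F)
\]
for $F'$ on any finer model of $T$. So the right adjoint exists and is computed by $R\pi_*F$. For general $u$ the same observation gives base change.

Now let $F\in\Perf(T')$. The closed immersion $e\colon T'\to J_{T'}$ is a section of the smooth morphism $G_{T'}\to T'$. So $e_*F$ is perfect and its formation commutes with base change in $T'$. By Lemma \ref{L:G}, a logarithmic alteration $Y$ of $J_{T'}$ restricts over $G_{T'}$ to some $G_{T''}$. The pullback of $e_*F$ to $Y$ is therefore the direct image of $F|_{T''}$ under the zero section $T''\to Y$. Adjunction, base change and the projection formula now follow from the usual ones.
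\end{proof}

The automorphism $(x,y)\mapsto(x,x+y)$ of $A\times_SA$ identifies $\mu$ with a projection. So Proposition \ref{P:push} applies to $\mu$, and we can define
\[
F*F'=\mu_*(p_1^*F\otimes p_2^*F').
\]
This product is commutative. It is associative, because base change and the projection formula identify both triple products with a direct image from the triple fiber product. For $\cN\in\DD(S)$ we have $p_2^*e_*\cN=(1\times e)_*\cN$ and $\mu\circ(1\times e)=\mathrm{id}$. Therefore
\begin{equation}\label{E:unit}
F*e_*\cN\cong F\otimes\cN ,
\end{equation}
naturally in $F$.

\section{Theta models and Poincar\'e bundles}

We now introduce the kernels of our transforms.

\begin{definition}
A \textbf{theta model} is a line bundle $L$ on a model $X$ of $A$ such that
\begin{itemize}
\item the restriction $L^\circ$ to $A^\circ$ induces the canonical principal polarization;
\item for some model $S'$ of $S$ receiving a morphism from $X$, the bundle $L$ is nef on the geometric fibers of $X\to S'$.
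\end{itemize}
\end{definition}

\begin{proposition}\label{P:theta}
Theta models exist.
\end{proposition}

\begin{proof}
Choose a general stability condition $\phi'$ of degree $g-1$ so close to the canonical one that $\phi'$-stable sheaves are canonically semistable. The corresponding fine compactified Jacobian $X$ is a model of $\LogPic^{g-1}$. Translation by $g-1$ times the first marking makes it a model of $A$. Let $\mathcal U$ be a universal sheaf and let $L=(\det R\Gamma(\mathcal U))^{-1}$. On the interior this is the bundle of the theta divisor.

Consider a complete irreducible curve in a geometric fiber of $X\to S$. For a canonically semistable sheaf of degree $g-1$, some twist by a line bundle $\mathcal M$ of multidegree zero has no cohomology \cite[\S3]{Ale}. Applying this at one point of the curve shows that $(\det R\Gamma(\mathcal U\otimes\mathcal M))^{-1}$ has a non-zero section along it. The degree of this bundle does not depend on $\mathcal M$, which moves in a connected family. So $L$ has non-negative degree on the curve.
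\end{proof}

Fix a theta model $L$ and define $P_L$ by \eqref{E:PL}. Its restriction $P^\circ$ to the interior is the Poincar\'e bundle, rigidified along the zero sections. There are unique isomorphisms
\begin{equation}\label{E:biext}
([\ell]\times[\ell])^*P^\circ\cong(P^\circ)^{\otimes\ell^2},\qquad
(\mu\times1)^*P^\circ\cong p_{13}^*P^\circ\otimes p_{23}^*P^\circ
\end{equation}
compatible with the rigidifications. By uniqueness, all diagrams formed from them commute.

\begin{definition}\label{D:Pl}
For $\ell\geq1$, use \eqref{E:biext} to regard $W_\ell=([\ell]\times[\ell])^*P_L-P_L^{\otimes\ell^2}$ as a boundary divisor. We set
\[
P_\ell=P_L\otimes\cO(W_\ell/\ell^2).
\]
\end{definition}

The bundle $P_L$ is symmetric in the two factors, and its rigidifications extend to trivializations along $A\times e$ and $e\times A$. Hence the same is true of $P_\ell$.

\section{A tropical vanishing theorem}\label{S:trop}

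In this section $R=k[[t]]$, with fraction field $K$, and $\Spec R\to S$ sends the generic point to $S^\circ$. We freely replace $R$ by finite extensions. We prove that $P_\ell$ has no cohomology on the special fiber, away from the zero section.

\subsection{Uniformization}
We recall the Raynaud uniformization and its Mumford models from \cite{BL} and \cite[\S\S3--4]{Gub}. There is an extension
\[
1\longrightarrow\TT\longrightarrow E\xrightarrow{\ q\ }B\longrightarrow0
\]
of an abelian scheme $B$ over $R$ by a split torus, whose formal completion is that of $G_R$. Let $M$ be the character lattice of $\TT$, of rank $r$, and let $N_\RR=\Hom(M,\RR)$. Write $q_*\cO_E=\bigoplus_{m\in M}E_m$. We have $J_K^\an=E^\an/\Lambda$ for a lattice $\Lambda\subset E(K)$. The map $\trop\colon E^\an\to N_\RR$ embeds $\Lambda$ as a lattice of full rank, and its kernel on $E(K)$ is $E(R)=G(R)$.

A $\Lambda$-periodic decomposition $\cC$ of $N_\RR$ into polytopes with integral vertices defines a \emph{Mumford model}. It is the quotient by $\Lambda$ of a formal scheme with an open subset $U_\Delta$ for each $\Delta\in\cC$. The set $U_\Delta$ is affine over $B$ and has generic fiber $\trop^{-1}(\Delta)$, and $U_\Delta\cap U_{\Delta'}=U_{\Delta\cap\Delta'}$. Logarithmic modifications correspond to subdivisions of $\cC$. A line bundle on a logarithmic alteration defines a metric on its generic fiber, since a power of it descends to the coarse space.

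The pullback of $L_K$ to $E^\an$ is $q^*H$, where $H$ defines a principal polarization of $B$. An element $\lambda\in\Lambda$ acts on $q^*H$ by an isomorphism that is homogeneous for $\TT$, of weight $\beta(\lambda)$ up to a sign convention. Since the polarization is principal, $\beta\colon\Lambda\to M$ is an \emph{isomorphism}. The pairing $Q(\lambda,x)=\langle\beta(\lambda),x\rangle$ extends to a positive definite symmetric form on $N_\RR$.

We say that a metric on $q^*H$ is \emph{given by} a function $f$ on $N_\RR$ if it equals $\exp(-f\circ\trop)$ times the metric defined by $H$. We use the same language for other line bundles on $B$. The canonical metric of $L_K$ is given by a quadratic function $f_\can$ with quadratic part $\frac12Q(x,x)$. By (J3), the metric defined by the theta model is given by a rational piecewise affine function
\[
f=f_\can+h,\qquad h\text{ continuous and $\Lambda$-periodic}.
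\]
The bend of $f$ along a cell of codimension one is a positive multiple of the degree of $L$ on the corresponding toric curve. Since $L$ is relatively nef, \emph{the function $f$ is convex}.

\begin{lemma}\label{L:metric}
Let $a\in J(K)$, with a lift $\tilde a\in E(K)$. Put $\alpha=\trop(\tilde a)$, $b=q(\tilde a)\in B(R)$ and $H_b=t_b^*H\otimes H^{-1}$. Then the restriction of $P_\ell$ to $J_K\times\{a\}$ pulls back to $q^*H_b$, and the action of $\Lambda$ on it preserves $\TT$-weights. Its metric is given by a function $F$ with the following property. For $m\in M$ and $v=\alpha+\beta^{-1}(m)$, let $F_m=F+\langle m,\cdot\rangle$. Then:
\begin{enumerate}[label=(\roman*)]
\item if $v=0$, the function $F_m$ is constant;
\item if $v\neq0$, then for each $x$ the function $s\mapsto F_m(x+sv)$ is non-decreasing, and tends to $\pm\infty$ as $s\to\pm\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
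The restriction is $t_a^*L_K\otimes L_K^{-1}$. It pulls back to $q^*H_b$, and the weights $\beta(\lambda)$ of the two factors cancel.

The metric of $P_L$ differs from the canonical metric of $P^\circ$ by the function $h(x+y)-h(x)-h(y)+h(0)$. The isomorphisms \eqref{E:biext} are isometries for canonical metrics. So the metric of $P_\ell$ differs from the canonical one by the same expression, with $h(x)$ replaced by $\ell^{-2}h(\ell x)$. Setting $y=\alpha$ gives
\[
F(x)=f_\ell(x+\alpha)-f_\ell(x)+\text{const},\qquad f_\ell(x)=f_\can(x)+\ell^{-2}h(\ell x).
\]
The function $f_\ell$ differs from $\ell^{-2}f(\ell x)$ by an affine function, so it is convex. For $\lambda\in\Lambda$, the difference $f_\ell(x+\lambda)-f_\ell(x)-\langle\beta(\lambda),x\rangle$ is independent of $x$. Taking $\lambda=\beta^{-1}(m)$, we obtain
\[
F_m(x)=f_\ell(x+v)-f_\ell(x)+\text{const}.
\]
This proves (i). Convexity of $f_\ell$ gives the monotonicity in (ii). Since $h$ is bounded, for fixed $x$ we have $F_m(x+sv)=s\,Q(v,v)+O(1)$, which gives the limits.
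\end{proof}

\subsection{An acyclic complex}
Let $\cC$ be a periodic polytopal decomposition of $N_\RR$, with oriented cells. Let $F$ be a function that is affine on each cell and integral at the vertices. Define a complex $C^\bullet(F)$ by
\[
C^i(F)=\prod_{\codim\Delta=i}k\cdot[\Delta].
\]
The differential is the cellular boundary, in which we keep only those facets $\Delta'$ of $\Delta$ with $\min_{\Delta'}F=\min_\Delta F$. If $F$ is constant, this is the complex of locally finite chains on $N_\RR$. Its cohomology is then $k$, in degree $0$.

\begin{lemma}\label{L:acyclic}
Suppose there is a vector $v\neq0$ such that every function $s\mapsto F(x+sv)$ is non-decreasing and tends to $\pm\infty$ as $s\to\pm\infty$. Then $C^\bullet(F)$ is acyclic.
\end{lemma}

\begin{proof}
For $c\in\ZZ$ let $V_c=\{F\geq c\}$, and let $\Sigma_c$ be the union of the cells contained in $V_c$. Sorting the cells by the minimum of $F$ shows that
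\[
C^\bullet(F)=\prod_{c\in\ZZ}C^{\mathrm{lf}}_{r-\bullet}(\Sigma_c)\big/C^{\mathrm{lf}}_{r-\bullet}(\Sigma_{c+1}),
\]
where $C^{\mathrm{lf}}$ denotes locally finite cellular chains. These chains are dual to compactly supported cochains. It therefore suffices to prove that $H_c^*(\Sigma_c,k)=0$ for all $c$.

The fibers of $V_c\to N_\RR/\RR v$ are closed half-lines, which have no compactly supported cohomology. By base change for direct images with compact support, $H_c^*(V_c,k)=0$.

The complement $V_c\setminus\Sigma_c$ is the locally finite union of the sets $\operatorname{relint}(\Delta)\cap V_c$, over the cells $\Delta\not\subset V_c$. Each of these is empty or homeomorphic to a closed half-space. Filtering by dimension gives $H_c^*(V_c\setminus\Sigma_c,k)=0$. Hence $H_c^*(\Sigma_c,k)=0$.
\end{proof}

\subsection{Vanishing on the special fiber}

\begin{theorem}\label{T:vanish}
Let $a\in J(R)$, and let $Z\to J_R$ be a logarithmic alteration that is weakly semistable over $R$. Let $\cP$ be a line bundle on $Z$ that extends the restriction of $P_\ell$ to $J_K\times\{a\}$ and induces its metric. If $a$ does not reduce to the origin of $J_k$, then
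\[
H^j(Z_k,\cP)=0\qquad\text{for all }j.
\]
\end{theorem}

\begin{proof}
We keep the notation of Lemma \ref{L:metric}. If $\alpha\in\Lambda$, we choose the lift $\tilde a$ so that $\alpha=0$.

\emph{Step 1: the local weight decomposition.}
By (J3), the coarse space $\overline Z$ of $Z$ is the Mumford model of some decomposition $\cC$. The function $F$ is affine on its cells. After enlarging $R$, we may assume that the vertices of $\cC$ and the values of $F$ at them are integral. Let $\cF$ be the direct image of $\cP|_{Z_k}$ on $\overline Z_k$. Direct image to the coarse space is exact, so it suffices to prove that $\cF$ has no cohomology.

Since $Z_k$ is reduced, the sections of $\cP$ over a formal open set are the analytic sections of norm at most one. Over the part of $U_\Delta$ above an affine open subset of $B$, an analytic section is a convergent series $\sum_ms_m$, where $s_m$ is a section of $(H_b\otimes E_m)_K$. The supremum norm on a fiber of $\trop$ is the Gauss norm. So the series has norm at most one exactly when, for every $m$, the section $s_m$ lies in $t^{-\min_\Delta F_m}(H_b\otimes E_m)$. Reducing modulo $t$, we obtain
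\begin{equation}\label{E:local}
H^j(U_{\Delta,k},\cF)=\bigoplus_{m\in M}H^j(B_k,H_b\otimes E_m)\cdot t^{-\min_\Delta F_m}.
\end{equation}
Restriction to a face $\Delta'$ is the identity on the summand of weight $m$ if $\min_{\Delta'}F_m=\min_\Delta F_m$. Otherwise it is zero.

\emph{Step 2: the spectral sequence.}
Let $j_\Delta\colon U_{\Delta,k}\to\overline Z_k$ be the natural \'etale map. The sheaves $\bigoplus j_{\Delta!}\ZZ$, summed over the $\Lambda$-orbits of cells of dimension $0,1,\dots,r$, form a complex under the cellular coboundary. Its stalk at a point of the stratum of $\Delta_0$ is the compactly supported cochain complex of the open star of $\Delta_0$. This star is an open ball of dimension $r$. So the complex is a resolution of the constant sheaf $\ZZ$. Applying $\Hom(-,\cF)$ gives a spectral sequence
\[
\mathsf E_1^{i,j}=\Big(\prod_{\codim\Delta=i}H^j(U_{\Delta,k},\cF)\Big)^{\Lambda}\ \Longrightarrow\ H^{i+j}(\overline Z_k,\cF).
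\]
There are finitely many orbits of cells, and $\Lambda$ preserves the weights. Hence \eqref{E:local} gives
\[
\mathsf E_1^{\bullet,j}=\bigoplus_{m\in M}\big(H^j(B_k,H_b\otimes E_m)\otimes C^\bullet(F_m)\big)^{\Lambda}.
\]
The group $\Lambda$ acts freely on the cells. So each complex in parentheses is a bounded complex of coinduced $\Lambda$-modules, and its invariants compute its group hypercohomology.

\emph{Step 3: the weights with $v\neq0$.}
If $\alpha+\beta^{-1}(m)\neq0$, the complex $C^\bullet(F_m)$ is acyclic by Lemmas \ref{L:metric} and \ref{L:acyclic}. So the weight $m$ does not contribute to $\mathsf E_2$. If $\alpha\notin\Lambda$, this applies to every $m$, and we are done.

\emph{Step 4: the remaining weight.}
Suppose that $\alpha=0$. Only $m=0$ remains, and $F$ is constant. Therefore
\[
\mathsf E_2^{i,j}=H^i\big(\Lambda,H^j(B_k,H_b)\big).
\]
Now $a\in G(R)$, and its reduction $\bar a\in E(k)$ is not zero by hypothesis.

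If $\bar a$ has non-zero image in $B_k$, then $H_b|_{B_k}$ is a non-trivial element of $\mathrm{Pic}^0(B_k)$, because $H$ is principal. It has no cohomology.

Otherwise $\bar a\in\TT(k)\setminus\{1\}$, and $H_b|_{B_k}$ is trivial. The action of $\lambda$ on $q^*H_b$ is the ratio of its action on $q^*H$, translated by $\tilde a$, and its action on $q^*H$. The latter has weight $\pm\beta(\lambda)$, so modulo $t$ this ratio is the scalar $\beta(\lambda)(\bar a)^{\pm1}$. Translations act trivially on $H^j(B_k,\cO)$. Thus $\Lambda$ acts on $H^j(B_k,H_b)$ through the character $\lambda\mapsto\beta(\lambda)(\bar a)^{\pm1}$. This character is non-trivial because $\beta$ is surjective. A lattice has no cohomology with coefficients in a non-trivial character, so $\mathsf E_2=0$.
\end{proof}

\section{The coherent Fourier--Mukai transform}\label{S:coh}

We now pass from one-parameter families to the whole base.

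\subsection{The direct image of the Poincar\'e bundle}

\begin{proof}[Proof of Theorem \ref{T:C}]
Choose a model $Y\to J$ of the second factor and a model $Z\to J\times_SY$ of $A\times_SA$, such that $P_\ell$ is defined on $Z$ and $Z\to Y$ is weakly semistable. Then $\cK=p_{2*}P_\ell$ is the usual derived direct image along $Z\to Y$. It is a perfect complex of Tor-amplitude $[0,g]$. By Lemma \ref{L:G}, the preimage of $G$ in $Y$ is $G_{S'}$ for a model $S'$ of $S$. The preimage of the zero section is $e(S')$.

We first determine the support of $\cK$. Let $y$ be a closed point of $Y$ outside $e(S')$. Choose $\Spec R\to Y$ that sends the closed point to $y$ and the generic point to the interior. Its image $a\in J(R)$ does not reduce to the origin. The base change $Z_R$ is a logarithmic alteration of $J_R$, weakly semistable over $R$. By Theorem \ref{T:vanish}, the derived fiber of $\cK$ at $y$ vanishes. Hence $\cK$ is supported on $e(S')$.

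The stack $Y$ is Cohen--Macaulay and $e(S')$ has codimension $g$. Locally $\cK$ is a complex of vector bundles in degrees $0,\dots,g$. By the acyclicity lemma \cite{PS}, it has cohomology only in degree $g$. The sheaf $\cH=H^g(\cK)$ then has projective dimension at most $g$ and support of codimension at least $g$. So it is Cohen--Macaulay, and its associated points are generic points of $e(S')$.

These points lie over $S^\circ$. There the statement is the classical one for abelian schemes \cite[\S13]{Mum}, \cite[\S1]{Lau}, so the ideal of $e(S')$ annihilates $\cH$ over $S^\circ$. As $\cH$ has no other associated points, this ideal annihilates $\cH$ everywhere. Thus $\cH=e_*\cH'$, where $\cH'=H^g(e^*\cK)$.

Finally, $P_\ell$ is trivial along $A\times e$. By base change, $e^*\cK\cong\pi_*\cO$. By \eqref{E:top}, we get $\cH'\cong\omega^{-1}$.
\end{proof}

Over $S^\circ$, the isomorphism just constructed depends only on the rigidified bundle $P^\circ$. In particular it is independent of $\ell$ there.

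\subsection{Convolution with theta}

\begin{proof}[Proof of Theorem \ref{T:A}]
Put $L^-=[-1]^*L^{-1}$. The automorphism $\sigma(x,y)=(x+y,-x)$ of $A\times_SA$ satisfies $\mu\circ\sigma=p_2$. Moreover
\[
\sigma^*(p_1^*L\otimes p_2^*L^-)=\mu^*L\otimes p_1^*L^{-1}=P_L\otimes p_2^*L\otimes e^*L^{-1}.
\]
By the projection formula and Theorem \ref{T:C},
\[
L*L^-\cong p_{2*}P_L\otimes L\otimes e^*L^{-1}\cong e_*\omega^{-1}[-g].
\]
This proves (1).

By associativity and \eqref{E:unit}, the functor $L*(-)$ is an equivalence, with quasi-inverse $(L^-*(-))\otimes\omega[g]$. The same change of variables gives
\[
\Phi_L(F)\cong L^{-1}\otimes e^*L\otimes\Big(L*[-1]^*(F\otimes L^{-1})\Big).
\]
So $\Phi_L$ is a composition of equivalences. Inverting them one at a time gives the functor with kernel
\[
p_1^*L\otimes p_2^*L\otimes\mu^*L^{-1}\otimes e^*L^{-1}\otimes\omega[g]=P_L^{-1}\otimes\omega[g].
\]
The last assertion is base change along $S^\circ\to S$.
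\end{proof}

\begin{remark}
Let $L$ and $L'$ be theta models that agree on $A^\circ$. Convolution with
\[
(L*[-1]^*L'^{-1})\otimes\omega[g]
\]
is an autoequivalence of $\DD(A)$ that restricts to the identity over $S^\circ$ and sends $L'$ to $L$. So every change of theta model gives a convolution symmetry that is only visible on the boundary, just as every boundary divisor gives a tensor symmetry.
\end{remark}

\section{The canonical Fourier--Mukai transform}

In this section $\cX$ denotes $S$ or a fiber power of $A$.

\subsection{The completed category}
Pullback, tensor product and the direct images of Proposition \ref{P:push} extend to the ind-completions $\Ind\DD(\cX)$, and there they commute with colimits. Base change and the projection formula continue to hold. Consider the object
\[
\cI=\colim_j\cO(-2^{-j}\partial).
\]
The natural map $\cI\to\cO$ induces an isomorphism $\cI\otimes\cI\cong\cI$.

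\begin{definition}\label{D:hat}
The \textbf{completed logarithmic derived category} $\DDh(\cX)$ is the full subcategory of those $F\in\Ind\DD(\cX)$ for which $\cI\otimes F\to F$ is an isomorphism.
\end{definition}

This subcategory is stable under all the operations above, and $\cI$ is its tensor unit.

\begin{lemma}
The functor $\DD(\cX)\to\DDh(\cX)$, $F\mapsto\cI\otimes F$, is fully faithful.
\end{lemma}

\begin{proof}
Let $\mathcal Q$ be the cone of $\cI\to\cO$, so that $\cI\otimes\mathcal Q=0$. For $\varepsilon>0$, the map $\cO\to\cO(\varepsilon\partial)$ factors through $\cI(\varepsilon\partial)$. So it becomes zero after tensoring with $\mathcal Q$. For $F,F'\in\DD(\cX)$ it follows that
\[
R\Hom(\cI\otimes F,\mathcal Q\otimes F')=R\!\lim_jR\Hom\big(F,\mathcal Q\otimes F'(2^{-j}\partial)\big)=0 .
\]
Hence
\[
R\Hom(\cI\otimes F,\cI\otimes F')=R\!\lim_jR\Hom\big(F,F'(2^{-j}\partial)\big).
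\]
Represent $F$ and $F'$ on a smooth model $X$ with normal crossing boundary. The direct image of $\cO(2^{-j}\partial)$ from a root stack of $X$ is $\cO_X(\lfloor2^{-j}\partial\rfloor)$, which is $\cO_X$ for large $j$. So the inverse system is eventually constant, with value $R\Hom(F,F')$.
\end{proof}

\subsection{The canonical Poincar\'e bundle}
Fix a line bundle on $\cX^\circ$. We call a sequence $(\cN_j)$ of extensions \emph{convergent} if $|\cN_{j+1}-\cN_j|\leq c\,4^{-j}\partial$ for some $c$. We call two such sequences \emph{equivalent} if $|\cN_j-\cN'_j|\leq c\,4^{-j}\partial$ for some $c$.

For a convergent sequence, the extensions $\cN_j(-2^{-j}\partial)$ increase for large $j$. We define its \emph{limit} to be
\[
\wh\cN=\colim_{j\gg0}\cN_j(-2^{-j}\partial).
\]
The transition maps are the unique ones that restrict to the identity on the interior. If $(\cN_j)$ and $(\cN'_j)$ are equivalent, the two increasing systems interleave, so their limits are canonically isomorphic. The same interleaving shows that limits commute with tensor products, and they clearly commute with pullback over $S$. The limit of the constant sequence $\cO$ is $\cI$. Consequently $\wh\cN$ is an invertible object of $\DDh(\cX)$.

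\begin{proposition}\label{P:Phat}
The sequence $(P_{2^j})$ is convergent. Its limit $\wh P$ is independent of $L$ and symmetric in the two factors. It satisfies
\begin{equation}\label{E:hat}
(\mu\times1)^*\wh P\cong p_{13}^*\wh P\otimes p_{23}^*\wh P,\qquad
p_{2*}\wh P\cong\cI\otimes e_*\omega^{-1}[-g].
\end{equation}
\end{proposition}

\begin{proof}
Write $[\ell]$ for multiplication by $\ell$ on all factors. If $|W|\leq c\,\partial$, then also $|[\ell]^*W|\leq c\,\partial$. Definition \ref{D:Pl} gives
\[
P_{2\ell}-P_\ell=\frac{[\ell]^*W_2}{4\ell^2}.
\]
Since $W_2$ is bounded, the sequence converges. For another theta model $L'$ we have
\[
P'_\ell-P_\ell=\ell^{-2}[\ell]^*(P_{L'}-P_L),
\]
so the two sequences are equivalent. Symmetry holds for each $P_\ell$.

Let $W=(\mu\times1)^*P_L-p_{13}^*P_L\otimes p_{23}^*P_L$, a boundary divisor by \eqref{E:biext}. The corresponding divisor for $P_\ell$ is $\ell^{-2}[\ell]^*W$. This proves the first isomorphism in \eqref{E:hat}.

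By Theorem \ref{T:C}, the object $p_{2*}\wh P$ is the colimit of a sequence with terms
\[
e_*\big(\omega^{-1}(-2^{-j}\partial)\big)[-g].
\]
A morphism between two such terms is a morphism of line bundles on a model of $S$. It is therefore determined by its restriction to $S^\circ$. There the transition maps are the identity. So they are the natural inclusions, which proves the second isomorphism.
\end{proof}

\begin{remark}\label{R:nogo}
The completion cannot be avoided if one wants a bilinear kernel. Suppose that some curve of the family has a non-separating node, and take $\Spec R\to S$ through the corresponding point. An extension of $P^\circ$ compatible with \eqref{E:biext} would induce the canonical metric. On $E^\an\times E^\an$ that metric is given by the non-zero bilinear form $Q(x,y)$. But the metric of a line bundle on a model is given by a piecewise affine function.
\end{remark}

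\subsection{Inversion, convolution and the modular group}

\begin{proof}[Proof of Theorem \ref{T:B}]
Independence of $L$ is part of Proposition \ref{P:Phat}.

Part (1). By base change and the projection formula, the kernel of $\wh\Phi\circ\wh\Phi$ is $p_{13*}(p_{12}^*\wh P\otimes p_{23}^*\wh P)$. By symmetry and \eqref{E:hat}, the object in parentheses is the pullback of $\wh P$ along $(x,y,z)\mapsto(y,x+z)$. So the kernel is
\[
\mu^*p_{2*}\wh P\cong\cI\otimes\mu^*e_*\omega^{-1}[-g].
\]
By base change, $\mu^*e_*\cO$ is the direct image of $\cO$ under $x\mapsto(x,-x)$. This is the kernel of $[-1]^*$. The formula follows, and it shows that $\wh\Phi$ is an equivalence.

Part (2). Let $p_3$ be the last projection of $A\times_SA\times_SA$. We have
\[
\wh\Phi(F*F')\cong p_{3*}\big(p_1^*F\otimes p_2^*F'\otimes(\mu\times1)^*\wh P\big).
\]
By \eqref{E:hat}, base change and the projection formula, this is $\wh\Phi(F)\otimes\wh\Phi(F')$. For the second isomorphism, apply the first to $\wh\Phi(F)$ and $\wh\Phi(F')$ and use (1).

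Part (3). Twisting from the base, we may assume that $e^*L$ is trivial. Since $L^\circ$ is symmetric, there is a unique rigidified isomorphism $[\ell]^*L^\circ\cong(L^\circ)^{\otimes\ell^2}$. Define the extension $L_\ell$ by $L_\ell^{\otimes\ell^2}\cong[\ell]^*L$. As in Proposition \ref{P:Phat}, the sequence $(L_{2^j})$ converges. Its limit $\wh L$ is symmetric, and
\[
\wh P\cong\mu^*\wh L\otimes p_1^*\wh L^{-1}\otimes p_2^*\wh L^{-1},
\]
because the same identity holds for each $\ell$. Put $\cN=\pi_*\wh L$. Base change gives
\[
\wh\Phi(\wh L)\cong\cN\otimes\wh L^{-1},\qquad
\Theta\,\wh\Phi\,\Theta(F)\cong\wh L*[-1]^*F .
\]
Apply $\Theta\,\wh\Phi$ to the second isomorphism. By (2), and since $\wh\Phi$ commutes with $[-1]^*$, we obtain
\[
\Theta\,\wh\Phi\,\Theta\,\wh\Phi\,\Theta(F)\cong\cN\otimes[-1]^*\wh\Phi(F).
\]
Replacing $F$ by $\wh\Phi(F)$ and using (1) gives the stated formula for $(\Theta\circ\wh\Phi)^3$.

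In particular, tensoring with $\cN$ is an autoequivalence of $\DDh(A)$. So $\cN\otimes F\cong\cI$ for some $F$, and restricting to the zero section shows that $\cN$ is invertible. Up to shifts and twists from the base, we now have $\wh\Phi^4=(\Theta\,\wh\Phi)^3=1$, and $\wh\Phi^2=[-1]^*$ commutes with $\Theta$. These are the defining relations of $\mathrm{SL}_2(\ZZ)$.
\end{proof}

\end{document}
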